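# VRRW on graphs of bounded degree: Almost sure behavior

Claude

*Autonomous unpublished manuscript*

**Abstract.** Volkov showed that on a graph of bounded degree the linearly vertex-reinforced random walk (VRRW) has finite range with positive probability, and conjectured that this probability is one. We prove the conjecture. We also show that the empirical occupation measure converges almost surely, and that its limit is carried by a complete multipartite subgraph and gives equal mass to the parts. This extends the theorem of Limic and Volkov from complete-like graphs to all graphs of bounded degree. The proof combines time reversal, a Ray–Knight martingale and a volume estimate for a Lotka–Volterra equation.

## 1. Introduction

Let $\mathcal G$ be a connected simple graph, finite or infinite, with at least two vertices. Write $x\sim y$ for adjacency, $A$ for the adjacency matrix and $B(x,k)$ for the ball of radius $k$ about $x$. Each vertex has a positive integer initial weight $Z(0,x)$. We assume that all degrees and initial weights are at most $D$.

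The VRRW starts at $X(0)=o$. Let $Z(n,x)$ be $Z(0,x)$ plus the number of visits to $x$ at times $1,\dots,n$. Given the past, the walk moves from $x=X(n)$ to $y\sim x$ with probability
$$\frac{Z(n,y)}{\sum_{z\sim x}Z(n,z)}.$$

**Theorem 1.** *Almost surely, the VRRW on $\mathcal G$ visits only finitely many vertices.*

The second theorem describes the behavior of the walk on this finite set.

**Theorem 2.** *Almost surely, $Z(n,\cdot)/n$ converges pointwise to a probability vector $\pi_\infty$ with the following properties.*

1. *The support $S$ of $\pi_\infty$ induces a complete $d$-partite graph for some $d\ge2$, and each part has mass $1/d$.*
2. *For every vertex $y$,*
$$\lim_{n\to\infty}\frac{\log Z(n,y)}{\log n}=\frac d{d-1}\sum_{x\sim y}\pi_\infty(x)\le1 .$$
3. *Every vertex visited infinitely often is within distance $2$ of $S$.*

Theorem 1 was conjectured by Volkov [13]. It was known for $\mathbb Z$, by Pemantle and Volkov [8], and for trees [13]. To our knowledge it is new already for $\mathbb Z^2$. On general graphs, localization had been established only with positive probability [2, 13].

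Pemantle [7] and Benaïm [1] related the occupation measure to the replicator equation. Limic and Volkov [5] proved its almost sure convergence on complete-like graphs, that is, complete graphs on at least three vertices with leaves attached, and on their multipartite analogues. Qin and Tarrès [9] gave shorter proofs and sharper rates for these graphs. We recover the main theorem of [5] in Section 4.4.

The limits allowed by Theorem 2 are exactly the stable equilibria of Benaïm and Tarrès [2, Theorem 2]. Thus we prove their conjecture on convergence to a stable equilibrium in the case where the reinforcement matrix is $A$. We do not prove that the inequality in part 2 is strict for $y\notin S$. On $\mathbb Z$ it is strict, by the five-site theorem of Tarrès [11].

The main obstacle is that the walk need not mix on the time scale on which its weights change. We give each vertex its own clock and count backward from the terminal value of that clock. In this parametrization the weights follow a Lotka–Volterra equation whether or not the walk mixes (Section 2). The equation contracts in so many directions that configurations with many heavy vertices occupy a very small volume. Time reversal converts small volume into small probability, and Theorem 1 follows (Section 3). Sharper forms of these estimates exclude unstable limits (Section 4). The rest of this section collects tools.

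Positive constants $c,C,C_0,\dots$ depend only on $D$ until Section 4. The Euclidean norm is $|\cdot|$, and Leb is Lebesgue measure. Sums over $xy$ run over unordered edges.

### 1.1. Continuous time

We use the embedding of Tarrès [12]; see also [9]. Take independent Gamma variables $W_x$ of shape $Z(0,x)$ and scale $1$, and independent unit Poisson processes $\mathcal N_x$. For a continuous-time walk $X_t$ with local times $T_x(t)$, set
$$w_x(t)=W_x\exp\sum_{y\sim x}T_y(t),\qquad \ell_x=\log w_x,\qquad Z_x(t)=Z(0,x)+\mathcal N_x(w_x(t)-W_x).$$
Let the walk jump to $x$ whenever $Z_x$ increases. Each $Z_x$ is a Yule process run with the clock $\sum_{y\sim x}T_y$. Hence there is no explosion, and the jump chain is the VRRW.

Let $\mathcal F_t$ be generated by $W$ and the path up to time $t$. In this filtration the walk jumps to a neighbor $y$ at rate $w_y$. Write
$$\mathcal Lf(x)=\sum_{y\sim x}w_y(f(y)-f(x)).$$

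There are variables $\alpha_x\ge2$, functions of $(W_x,\mathcal N_x)$ with bounded second moments, such that at all times
$$\alpha_x^{-4}\le W_x\le\alpha_x,\qquad |Z_x-w_x|\le w_x/2+\alpha_x .$$
Let $\Lambda_t$ consist of the vertices visited by time $t$ and their neighbors, and let $m_t$ be its size. The pair $(W_x,\mathcal N_x)$ is not used before $x$ enters $\Lambda_t$. The strong law therefore gives, almost surely,
$$\sum_{x\in\Lambda_t}\alpha_x\le Cm_t+O(1).\tag{1.1}$$
Every arrival at $x$ comes from a neighbor. So for $x\in\Lambda_t$, up to time $t$,
$$w_x\le3\sum_{y\sim x,\ y\in\Lambda_t}w_y+C\sum_{y\in B(x,1)\cap\Lambda_t}\alpha_y.\tag{1.2}$$
We also recall that at most $C^m$ connected sets of size $m$ contain $o$.

### 1.2. Time reversal

The next lemma reflects an invariant measure of the kind known for self-repelling walks [4]. Cotar and Thacker [3] used bounds of a similar nature for superlinear reinforcement.

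**Lemma 1.** *Let $\Lambda\ni o$ be a set of $m$ vertices, and let $\mathcal B\subset\mathbb R^\Lambda$ be measurable. For every $t$,*
$$\mathbb E\big[w_{X_t}(t)^{-1};\ X[0,t]\subset\Lambda,\ \ell(t)|_\Lambda\in\mathcal B\big]\le C^m\,\mathrm{Leb}(\mathcal B).$$

*Proof.* Given $\ell(0)$, a path through $x_0,\dots,x_n\in\Lambda$ with jump times $t_1<\dots<t_n$ has density at most
$$\prod_{i=1}^nw_{x_i}(t_i)\,\exp\Big(-\int_0^t\sum_{y\in\Lambda,\ y\sim X_r}w_y(r)\,dr\Big).$$
The weight of a vertex is constant while the walk is there, so
$$\prod_{i=1}^nw_{x_i}(t_i)=\frac{w_{x_n}(t)}{W_o}\prod_{i=1}^nw_{x_{i-1}}(t_i).$$
The last product, times the exponential, is the density of the reversed path for a walk on $\Lambda$ started from $(x_n,\ell(t))$. This walk has the same jump rates, but the log-weights of its neighbors decrease at unit speed. For fixed $(x_n,\ell(t))$ these densities have total mass at most $1$.

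For a fixed path, $\ell(0)\mapsto\ell(t)$ is a translation. The density of $\ell(0)|_\Lambda$, divided by $W_o$, is at most $C^m$. Change variables and sum over $x_n$. ∎

### 1.3. Traps

We use the following result of Volkov [13, Theorem 1.1], in the form of [2, Theorem 4]. Let $S$ induce a complete multipartite graph with at least two parts. Suppose that for each $y\notin S$ there are a part $V_i$ and a vertex $x\in S\setminus V_i$ such that $y$ has no neighbor in $V_i\cup\{x\}$. Then, for any starting point and initial weights, with positive probability the walk eventually stays within distance $1$ of $S$.

**Lemma 2.** *Almost surely on the event that the range is infinite, for all large $t$ at least $cm_t$ vertices satisfy $T_x(t)\ge c\log m_t$. In particular, $m_t\le t$ for all large $t$, whether or not the range is infinite.*

*Proof.* Fix a vertex $z$ and start from an edge at $z$. As long as a larger clique lies within distance $2$ of the current clique, move to it. Extend the final clique to a maximal induced complete multipartite graph $S$ with the same number of parts.

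No vertex has neighbors in all parts, so by maximality $S$ satisfies the condition above. Its $2$-neighborhood lies in $B(z,k)$, where $k=2D+2$. Apply the quoted result to the graph induced on $B(z,k)$. There are finitely many types of weighted balls. Hence a walk at $z$, with weights at most $D+1$ on $B(z,k+1)$, stays in $B(z,k)$ forever with probability at least $c$.

Let $o\notin B(z,k+2)$. When the discrete walk first enters $B(z,k+2)$, let $N_z$ be the total weight of its neighbors. Put $N_z=\infty$ if it never enters. With conditional probability at least $c/N_z$, the walk follows a geodesic to $z$ and then stays in $B(z,k)$. It can be confined eventually to at most $C$ such balls. Therefore $\mathbb E\sum_z1/N_z\le C$.

Almost surely, then, only $O(\sqrt m)$ vertices have $N_z\le\sqrt m$. With $m=m_t$ large, at least $cm$ visited vertices are consequently within distance $k+3$ of a vertex $y$ with $Z_y(t)\ge\sqrt m/D$. So there are at least $cm$ such $y$. By (1.1), all but $O(m^{3/4})$ of them have $\alpha_y\le m^{1/4}$. For these, $w_y(t)/W_y\ge cm^{1/4}$, so some neighbor has local time at least $c\log m$. ∎

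## 2. Local clocks

Fix a horizon $t$, and write $\Lambda=\Lambda_t$ and $m=m_t$. Vectors, neighbors and $A$ are restricted to $\Lambda$ until Section 3.3. Define
$$U_x(r)=\int_0^r\frac{dT_x}{w_x},\qquad s_x(r)=U_x(t)-U_x(r).$$
We call $U_x$ the clock of $x$, and $s_x$ its remaining time.

### 2.1. Clocks of neighbors

Put
$$\mathcal A_{xy}=\int_0^t(\sqrt{s_x}-\sqrt{s_y})^2\,d(w_xw_y).$$
For constant conductances, the martingale in the next proof is that of Sabot and Tarrès [10]. Increasing conductances contribute the term $\mathcal A_{xy}$, with a favorable sign.

**Lemma 3.** *Almost surely, $\sum_{xy}\mathcal A_{xy}\le Ct$ for all large $t$.*

*Proof.* First let $\Lambda\ni o$ be a deterministic connected set of size $m$, and let $u\in(0,\infty)^\Lambda$. Put $\Phi_x=\sqrt{u_x-U_x}$ and
$$M_r=\prod_{x\ne X_r}\Phi_x(r)^{-1}\exp\Big(-\int_0^r\frac{\mathcal L\Phi}{\Phi}(X)\Big).$$
Kill $M$ when the walk leaves $\Lambda$ or some $\Phi_x$ vanishes. The product is constant between jumps, and a jump from $x$ to $y$ multiplies it by $\Phi_y/\Phi_x$. Thus $M$ is a nonnegative supermartingale.

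Let $\mathcal E=\sum_{xy}w_xw_y(\Phi_x-\Phi_y)^2$. The part of its derivative due to the change in $\Phi$ is $(\mathcal L\Phi/\Phi)(X)$. Hence, before killing,
$$\frac{M_t}{M_r}=\frac{\prod_{x\ne X_r}\Phi_x(r)}{\prod_{x\ne X_t}\Phi_x(t)}\exp\Big(\mathcal E_r-\mathcal E_t+\sum_{xy}\int_r^t(\Phi_x-\Phi_y)^2d(w_xw_y)\Big).\tag{2.1}$$

Consider all choices of integers $j_x\ge0$ and points $u_x\in2^{-j_x}\mathbb N$. The numbers $\prod_x4^{-j_x}(1+u_x)^{-2}$ sum to at most $2^m$. The maximal inequality and a union bound give an almost surely finite $\Xi$ such that, for all $\Lambda,j,u$,
$$\sup_rM_r/M_0\le\Xi\,C^m\prod_x4^{j_x}(1+u_x)^2.\tag{2.2}$$

Now take $\Lambda=\Lambda_t$. Let $j_x\ge0$ be least with $2^{j_x}\ge\max_{y\sim x}w_x(t)w_y(t)$, and choose $u_x-U_x(t)\in[2^{-j_x},2^{1-j_x})$. By (1.1), Lemma 2 and $U_x\le T_x/W_x$,
$$\sum_x\big(1+j_x+\log(1+u_x)\big)\le Ct.$$
So the prefactor in (2.1) is at least $e^{-Ct}$, and $\mathcal E_t\le Cm$. Since $0\le\Phi_x-\sqrt{s_x}\le2^{(1-j_x)/2}$, each integral in (2.1) with $r=0$ is at least $\mathcal A_{xy}/2-2$. Compare with (2.2). ∎

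### 2.2. Aligned weights

For $s>0$, let $\tau_x(s)$ be the first time at which $s_x\le s$. Let $\hat w_x(s)=w_x(\tau_x(s))$ if $s<U_x(t)$, and $\hat w_x(s)=0$ otherwise. With $s=e^{-\theta}$, define
$$\tilde T_x(\theta)=T_x(\tau_x(s))=\int_s^\infty\hat w_x(\sigma)\,d\sigma,\qquad \lambda(\theta)=\log W+A\tilde T(\theta),\qquad v_x=e^{\lambda_x-\theta}.$$
Thus $\tilde T_x'(\theta)=s\hat w_x(s)$ and $\lambda(\infty)=\ell(t)$. If $\tilde T'$ were equal to $v$, we would have the Lotka–Volterra equation $v_x'=v_x((Av)_x-1)$.

Let $a_x$ be the sum of the $\alpha_y$ and the $\mathcal A_{yz}$ over the vertices and edges of $\Lambda\cap B(x,3)$. For large $t$,
$$\sum_xa_x\le Ct.\tag{2.3}$$
Put $b_x=C_0\log a_x$, where $C_0$ is a large constant.

**Lemma 4.** *There is a constant $K$ such that, for $\theta\ge b_x$ and $y\in\Lambda\cap B(x,1)$,*
$$v_y(\theta)\le K,\qquad|\tilde T_y'(\theta)-v_y(\theta)|\le Ce^{-\theta/10}.$$
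*Moreover, $\tilde T_x(\theta)\le C(\theta+b_x)$ for all $\theta\ge0$.*

*Proof.* Write $a=a_x$. We prove the two bounds at $x$ using only data in $B(x,2)$, so that they also hold at its neighbors. The last assertion then follows from $\tilde T_x\le\lambda_y-\log W_y$ for $y\sim x$.

*Step 1.* For any edge $xy$, at any time with $s_y\ge s_x$,
$$w_xw_y^2(s_y-s_x)^3\le32\,\mathcal A_{xy}\,s_y.\tag{2.4}$$
Indeed, the clock of $y$ must still advance by $(s_y-s_x)/2$. During that period the gap keeps at least half its present size. Now use $d(w_xw_y)\ge w_xw_y^2\,dU_y$.

*Step 2.* We claim that $w_x(r)s_x(r)\le C$ whenever $s_x(r)\le1/a$. We may assume $w_x(r)\ge Ca$. By (1.2), some neighbor $y$ has $w_y(r)\ge cw_x(r)$. At time $r$, put $\mu=\min(w_x,w_y)\ge a$ and $\bar s=\max(s_x,s_y)$.

Let $r_j\ge r$ be the first time at which both weights are at least $e^j\mu$, or $t$ if there is none. Between $r_j$ and $r_{j+1}$, one of $T_x,T_y$ increases by at most $1$. Its clock therefore increases by at most $e^{-j}/\mu$. By (2.4), $|s_x-s_y|\le C(a\bar s)^{1/3}e^{-j}/\mu$ at time $r_j$. Summing over $j$ gives
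$$\mu\bar s\le C+C(a\bar s)^{1/3}\le C+C(\mu\bar s)^{1/3},$$
which proves the claim. The same claim holds at the neighbors of $x$.

*Step 3.* Let $s=e^{-\theta}\le a^{-C_0}$ and $\eta=s^{1/10}$. Suppose that $w_x(r)\ge\eta/s$, and let $y\sim x$. We prove:

(i) if $s_x(r)\le s$, then $\tilde T_y(\theta)-T_y(r)\le C\eta$;

(ii) if $s_x(r)=s$, then $T_y(r)-\tilde T_y(\theta)\le C\eta$.

In (i) we may assume $s_y(r)>s$, and the difference is $\int_s^{s_y(r)}\hat w_y$. We have
$$\int_s^{s_y(r)}\hat w_y(\sigma)^2(\sqrt\sigma-\sqrt s)^2\,d\sigma\le\frac a{w_x(r)}\le\frac{as}\eta.$$
By Step 2, the range $\sigma\le(1+\eta)s$ contributes at most $C\eta$. By Cauchy–Schwarz, the range $(1+\eta)s\le\sigma\le1$ contributes at most $C\sqrt{as}/\eta$. Since $\hat w_y\ge a^{-4}$, the range $\sigma\ge1$ contributes at most $Ca^5s/\eta$. This proves (i).

In (ii) we may assume $s_y(r)<s$. The difference is at most $w_y(s-s_y)$, evaluated at $r$. By (2.4), $w_y(s-s_y)^3\le Cas^3/\eta^2$. If $s_y\le s/2$, this gives $w_ys\le C\eta$. Otherwise $w_y\le C/s$ by Step 2, and $(w_y(s-s_y))^3\le Cas/\eta^2\le C\eta^3$. This proves (ii).

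*Step 4.* If $\hat w_x(s)\ge\eta/s$, take $r=\tau_x(s)$ in Step 3. Then $|\log\hat w_x(s)-\lambda_x(\theta)|\le C\eta$, and Step 2 completes the proof in this case.

If $\hat w_x(s)<\eta/s$, then $w_x(\tau_x(s))<\eta/s$. Either $w_x$ stays below $\eta/s$ until $t$, or (i) applies when it reaches that value. In both cases $v_x(\theta)\le C\eta$. ∎

Fix a smooth nondecreasing function $\varphi$ such that $\varphi(u)=e^u$ for $u\le\log K$ and $\varphi,\varphi',\varphi''$ are bounded. Apply it to vectors coordinatewise, and define
$$\xi(\theta)=\int_\theta^\infty\big(\tilde T'(h)-\varphi(\lambda(h)-h)\big)\,dh,\qquad\bar\lambda=\lambda+A\xi .$$
By Lemma 4, $|\xi_x|\le Ce^{-\theta/10}$ for $\theta\ge b_x$, and $|\xi_x|\le Cb_x$ for $0\le\theta\le b_x$. Hence $\xi_x^2\le Ca_xe^{-c\theta}$. We conclude that
$$\bar\lambda'=A\varphi(\bar\lambda-\theta-A\xi),\qquad|\xi(\theta)|^2\le Cte^{-c\theta},\qquad\bar\lambda(\infty)=\ell(t).\tag{2.5}$$

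## 3. Analysis on graphs of bounded degree

Most of this section is devoted to the following statement.

**Proposition 1.** *Almost surely, for all large $t$,*
$$\int_t^\infty\frac{dr}{w_{X_r}(r)}\le e^{-t^{1/3}}.$$

### 3.1. A volume estimate

The next lemma is deterministic. Its proof uses a monotone indefinite quadratic form, a classical source of lower bounds on Lyapunov exponents [14]. Put
$$\Pi(u)=\sum_{xy}\varphi'(u_x)\varphi'(u_y).$$

**Lemma 5.** *There is a constant $C_1$ with the following property. Let $\Lambda$ be a graph on $m$ vertices with degrees at most $D$. Let $R\ge2$, $L\ge1$ and $h,g\ge0$, and put $\rho=e^{-C_1L}$. Consider the convergent solutions on $[h,\infty)$ of $\lambda'=A\varphi(\lambda-\theta+\zeta)$ for which*
$$\int_h^\infty|\zeta|^2\le m\rho^2,\qquad\|\lambda(h)\|_1,\ \|\lambda(\infty)\|_1\le Rm,\qquad\int_h^{h+L}\Pi(\lambda-\theta)\,d\theta\ge g.$$
*The set of their limits has Lebesgue measure at most $(CR)^{2m}e^{-cg}$.*

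*Proof.* The set of limits is analytic, hence measurable. Let $E_+,E_-,E_0$ be the positive, negative and null subspaces of $A$. On $E_+\oplus E_-$ define
$$(a,b)=\langle a,|A|^{-1}b\rangle,\qquad\|a\|^2=(a,a),\qquad Q(a)=\langle a,A^{-1}a\rangle=\|a^+\|^2-\|a^-\|^2.$$
Then $|a|\le\sqrt D\,\|a\|$. The $E_0$-component of a solution is constant.

The $\ell^1$-ball of radius $(R+1)m$ meets at most $(CR)^m$ unit lattice cubes. Every orthogonal projection of a unit cube has volume at most $C^m$. So every orthogonal projection of the ball has volume at most $(CR)^m$. By Fubini's theorem, it suffices to fix the $E_0$- and $E_+$-components of the limit and bound the volume of the resulting fiber by $(CR)^me^{-cg}$.

*Separation.* Take two solutions with the same $E_0$-component. Let $\Delta$, $\Delta\varphi$ and $\Delta\zeta$ be the differences of $\lambda$, of $\varphi(\lambda-\theta+\zeta)$ and of $\zeta$. Since $\varphi$ is monotone and Lipschitz,
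$$Q(\Delta)'=2\langle\Delta,\Delta\varphi\rangle\ge c|\Delta\varphi|^2-2|\Delta\zeta||\Delta\varphi|\ge-C|\Delta\zeta|^2.\tag{3.1}$$

Put $\rho_1=C\sqrt m\,\rho$ with $C$ large. Choose a maximal $\rho_1$-separated subset of the fiber for $\|\cdot\|$, of size $N$, and one solution for each of its points. At time $h+L$, (3.1) gives
$$\|\Delta^-\|^2\ge\|\Delta^+\|^2+\rho_1^2/2$$
for every pair. By Kirszbraun's theorem, the $N$ positions at that time lie on the graph of a $1$-Lipschitz map $E_-\to E_+$, translated by the common $E_0$-component. The $\|\cdot\|$-balls of radius $\rho_1/3$ about their $E_-$-projections are disjoint.

Flow the graph backward to time $h$ by the equation with $\zeta=0$. By (3.1), its chords keep $Q\le0$, so its projection to $E_-$ stays injective. By Gronwall's inequality, if $C_1$ is large, an orbit starting above one of the balls stays within Euclidean distance $\sqrt m/L$ of the corresponding solution. As $\Pi$ is $C\sqrt m$-Lipschitz, such an orbit satisfies $\int_h^{h+L}\Pi\ge g-Cm$.

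*Expansion.* Along almost every orbit, the tangent space is at each time the graph of a linear contraction $\Gamma:E_-\to E_+$. Put $g_x=Ae_x$. In backward time, the logarithmic derivative of the projected volume is
$$\sum_x\varphi'(\lambda_x-\theta)\,\kappa_x,\qquad\kappa_x=\|g_x^-\|^2-(g_x^+,\Gamma g_x^-).$$
Since $Q(g_x)=A_{xx}=0$, we have $\kappa_x\ge\frac12\|g_x^+-\Gamma g_x^-\|^2$.

If $x\sim y$, then $f=g_x+g_y$ satisfies $Q(f)=2$ and $\|f\|^2\le2D$. Therefore
$$\|f^+-\Gamma f^-\|\ge\|f^+\|-\|f^-\|\ge D^{-1/2},$$
and $\kappa_x+\kappa_y\ge1/(4D)$. So the logarithmic derivative is at least $c\Pi$.

Let $\omega$ be the Lebesgue measure of a $\|\cdot\|$-ball of radius $\rho_1/3$ in $E_-$. At time $h$, the projected images of our balls are disjoint and lie in the projection of the $\ell^1$-ball of radius $(R+1)m$. The area formula gives $N\omega e^{cg-Cm}\le(CR)^m$. By maximality, the fiber has volume at most $3^mN\omega$. ∎

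### 3.2. Proof of Proposition 1

Let $t\in(n-1,n]$ be large, and use the notation of Section 2. Put
$$R=Cn/m\ge2,\qquad F(\theta)=\sum_x\tilde T_x(\theta),\qquad h_j=(1+\varepsilon)^jC_2\log R .$$
Choose the constant $\varepsilon$ small and then $C_2$ large. By (2.5), for every $j\ge0$ the curve $\bar\lambda$ satisfies the first two conditions of Lemma 5 with $h=h_j$ and $L=\varepsilon h_j$.

We next bound the integral of $\Pi$ from below. If $b_x\le h_j$, Lemma 4 gives $v_x'=v_x((Av)_x-1)+O(e^{-\theta/10})$ on $[h_j,h_{j+1}]$. Hence
$$\tilde T_x(h_{j+1})-\tilde T_x(h_j)=\int_{h_j}^{h_{j+1}}v_x(Av)_x\,d\theta+O(1).$$
If $b_x>h_j$, this increment is at most $Cb_x\le Ca_xe^{-ch_j}$. Summing, and using (2.3) and (2.5), we get
$$F(h_{j+1})-F(h_j)\le2\int_{h_j}^{h_{j+1}}\Pi(\bar\lambda-\theta)\,d\theta+Cm.\tag{3.2}$$

Put $G=C_3(m\log R+\sqrt n)$, with $C_3$ a large constant. We claim that, almost surely for all large $t$,
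$$F(h_{j+1})-F(h_j)\ge G\quad\text{for some }h_j\le2n.\tag{3.3}$$

Suppose that (3.3) fails. Lemma 4, (2.3) and concavity of the logarithm give $F(h_0)\le Cm\log R$. Also $F(\infty)-F(2n)\le m$, because all weights are at most $e^{2n}$. Therefore
$$F(\theta)\le CG\log\theta\quad(\theta\ge2),\qquad t\le CG\log n .$$
The second inequality forces $R\le\log^2n$. So $m\ge n/\log^2n$ and $G\le Cm\log\log m$. This is impossible for large $n$ if the range is finite.

If the range is infinite, put $h=\sqrt{\log m}$. By (2.3), only $o(m)$ vertices have $b_x>h$. Among the others, at most $CF(2^i)2^{-i}$ have $\lambda_x(2^i)>2^i/4$, for each $2^i\ge h$. Summed over $i$, this is at most $CG(\log h)/h=o(m)$.

Every remaining vertex has $v_x(\theta)\le e^{-\theta/2}$ for $\theta\ge h$. By Lemma 4, it satisfies $T_x(t)\le Ch=o(\log m)$. This contradicts Lemma 2 and proves (3.3).

There are $O(\log n)$ choices of $j$. By (3.2), (3.3) and Lemma 5, $\ell(t)$ belongs to a deterministic set $\mathcal B(\Lambda_t,n)$ of volume at most $e^{-C_4m-\sqrt n}$. We can make $C_4$ as large as we wish by increasing $C_3$. Summing Lemma 1 over connected sets gives
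$$\mathbb E\int_{n-1}^n\frac{1\{\ell(t)\in\mathcal B(\Lambda_t,n)\}}{w_{X_t}(t)}\,dt\le e^{-\sqrt n}.$$
Markov's inequality and the Borel–Cantelli lemma complete the proof. ∎

### 3.3. Proof of Theorem 1

From now on, $s_x,\hat w,\tilde T,\lambda,v$ are defined on all of $\mathcal G$ with horizon $t=\infty$. Proposition 1 says that, for large $r$,
$$\sum_xs_x(r)\le e^{-r^{1/3}}.\tag{3.4}$$

Given a large $\theta$, compare with the horizon $t=\theta^6$. The remaining times differ by at most $e^{-\theta^2}$, and $b_x\le C\log\theta$ on $\Lambda_t$. Thus Lemma 4 transfers to the infinite horizon on $\Lambda_t$, with different constants. Off $\Lambda_t$, both $\tilde T(\theta)$ and $A\tilde T(\theta)$ vanish.

It follows that $p_x=v_x-W_xe^{-\theta}$ is nonnegative, bounded by $C$, and supported on at most $\theta^6$ vertices. It satisfies
$$\|\tilde T'-p\|_1+\sum_x\big|p_x'-p_x((Ap)_x-1)\big|\le Ce^{-c\theta}.\tag{3.5}$$

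We show that $p$ converges, adapting the argument of Losert and Akin [6], which was brought to the study of VRRW in [2]. Let $H=\frac12\langle p,Ap\rangle-\|p\|_1$. Up to errors $O(e^{-c\theta})$,
$$H'=\sum_xp_x((Ap)_x-1)^2,\qquad(\|p\|_1)'=\|p\|_1+2H.$$
The first identity bounds $H$ from below. The second then bounds $\|p\|_1$ from above, since otherwise it would grow exponentially. So $H$ has a finite limit $H_\infty$, and $H\le H_\infty+Ce^{-c\theta}$.

Choose $\theta_j\to\infty$ along which $\sum_xp_x((Ap)_x-1)^2\to0$. The set $\{(Ap)_x\ge1/2\}$ has bounded size, and the mass of $p(\theta_j)$ outside it tends to zero. Along a subsequence, these sets together with their $1$-neighborhoods are isomorphic, and the transported vectors converge.

We obtain copies $q^j$ of one finitely supported vector such that
$$\|p(\theta_j)-q^j\|_1\to0,\qquad H(q^j)=H_\infty,\qquad Aq^j=1\text{ on the support of }q^j.$$
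Some $\gamma>0$, independent of $j$, bounds from below the nonzero entries of $q^j$ and of $|Aq^j-1|$.

For $q=q^j$, put
$$\mathcal V=\sum_x\Big(p_x-q_x-q_x\log\frac{p_x}{q_x}\Big)+2\sum_{x:(Aq)_x<1}p_x ,$$
where the logarithmic term is zero if $q_x=0$. Suppose that $\|p-q\|_1\le\gamma/2$. Up to $O(e^{-c\theta})$, the derivative of the first sum is
$$\langle p-q,Ap-1\rangle=2(H-H_\infty)+\sum_xp_x(1-(Aq)_x).$$
The derivative of the second term cancels the positive part of the last sum. Hence $\mathcal V'\le Ce^{-c\theta}$.

Uniformly in $j$, $\mathcal V$ is small exactly when $\|p-q\|_1$ is small. So $\sup_{\theta\ge\theta_j}\|p(\theta)-q^j\|_1\to0$. Consequently $p$ converges in $\ell^1$ to a finitely supported vector $v^*$, with $Av^*=1$ on its support.

Now $\tilde T(\theta)/\theta\to v^*$ and each $v_x$ is bounded, so $Av^*\le1$ everywhere. Off the finite set $S^*=\{Av^*=1\}$, the entries of $Av^*$ are bounded away from $1$. By (3.5), the mass of $p$ off $S^*$ decays exponentially. Therefore
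$$\sum_{x\notin S^*}T_x(\infty)<\infty.\tag{3.6}$$
By Lemma 2, the range is finite. ∎

Since $\sum_xT_x(t)=t$, (3.6) also shows that $v^*\ne0$.

## 4. Identification of the limit

On the event $\{\Lambda_\infty=\Lambda\}$, the walk coincides with the walk on the graph induced on $\Lambda$. By Theorem 1 we may therefore assume that $\mathcal G$ is finite, with $m$ vertices. Then $v(\theta)\to v^*$.

Call a nonzero vector $q\ge0$ an *equilibrium* if $Aq\le1$, with equality on its support. Fix an equilibrium $q$ with support $S$, and put $\nu=Aq$. Constants may now depend on $\mathcal G$ and $q$.

For small $\varepsilon>0$, let $\Omega$ be the event that $|v^*-q|<\varepsilon$ and that the almost sure asymptotic estimates we use hold from a prescribed deterministic time on. Countably many such events cover $\{|v^*-q|<\varepsilon\}$ up to a null set. The symbol $\varepsilon'$ denotes a deterministic quantity that tends to zero with $\varepsilon$ and may change from line to line. We write $f\preceq g$ for $f\le e^{\varepsilon'\theta}g$, and $f\approx g$ when also $g\preceq f$.

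Two numbers govern the argument:

- $n_+$ is the number of positive eigenvalues of $A$ restricted to $S$.
- $\beta\le1$ is the largest number such that any two vertices of $S$ are joined by a path whose edges $xy$ satisfy $\nu_x+\nu_y\ge1+\beta$.

If $S$ is connected, then $\beta=1$.

**Proposition 2.** *If $\beta<1$ or $n_+\ge2$, then $\mathbb P(\Omega)=0$ for all small $\varepsilon$.*

### 4.1. Sharper estimates

Start the supermartingales of Lemma 3 at each time $r\in e^{-n^2}\mathbb Z\cap[n-1,n]$. This costs a factor $e^{2n^2}$ in (2.2). Take $t=n^6$ and retain $\mathcal E_r$ in (2.1). By (3.4), passing to the infinite horizon and to intermediate times changes the remaining times by $O(e^{-n^2})$. Hence, almost surely for large $r$,
$$w_xw_y(\sqrt{s_x}-\sqrt{s_y})^2\le r^7\quad\text{on every edge}.\tag{4.1}$$

We repeat Steps 3 and 4 of Lemma 4 with (4.1), assuming now that $w=w_x(r)\ge s^{-1/2}$. By (3.4), the times at which we need (4.1) are at most $\theta^3$, so its right side is at most $P=\theta^{21}$.

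In (i), we have $\hat w_y(\sigma)\le P/(w(\sqrt\sigma-\sqrt s)^2)$. Splitting the integral at $\sigma=s(1+w^{-1/2})$ bounds it by $CP\theta w^{-1/2}$. In (ii), the bound $w_ys_y\le C$ gives $w_y(s-s_y)\le P/w+C\sqrt{P/w}$. Consequently
$$|\tilde T'(\theta)-v(\theta)|\le\theta^Ce^{-\theta/2}.\tag{4.2}$$
Write $\theta_x(r)=-\log s_x(r)$. On $\Omega$, the same bounds give
$$|T_y(r)-\tilde T_y(\theta_x(r))|\le\theta_x(r)^Ce^{-\theta_x(r)/2}\qquad(x\in S,\ y\sim x).\tag{4.3}$$
In particular, $\ell_x(r)=\theta_x(r)+O(1)$ for $x\in S$.

We also need a consequence of the matrix-tree theorem. Hitting probabilities for $\mathcal L$, and the entries of $(1-\mathcal L)^{-1}$, are ratios of polynomials in $w$ with nonnegative coefficients. Their time derivatives are therefore at most $C$ times their values in absolute value.

**Lemma 6.** *On $\Omega$, the time spent outside $S$ in a late unit interval is $O(\varepsilon)$. For large $r$, with $\theta=r/\|q\|_1$,*
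$$w_y\approx e^{\nu_y\theta}\ \text{ and }\ s_y\preceq e^{-\theta}\quad\text{for all }y,\qquad s_x\approx e^{-\theta}\quad\text{for }x\in S,$$
$$|s_x-s_y|\preceq e^{-(1+\nu_x+\nu_y)\theta/2}\quad\text{for }x\sim y.$$

*Proof.* If $\nu_y=0$, then $T_y(\infty)<\infty$ by (3.6). If $y\notin S$ has a neighbor $x\in S$, use (4.3), the bound $\tilde T_y'=O(\varepsilon)$, and the fact that $\theta_x$ grows by $O(1)$ in unit time. This proves the first assertion.

Let $f=(1-\mathcal L)^{-1}1_y$. Reversibility gives $f(x)\le w_y/w_x$. The process $e^{-Cr}f(X_r)+\int_0^re^{-Cr'}dT_y(r')$ is a supermartingale. So, from a stopping time at which the walk is at $x$, the expected time at $y$ in the next two units is at most $Cw_y/w_x$.

By Borel–Cantelli, the following holds for all large $n$. If the walk visits $x$ in $[n,n+1]$, and $\ell_x-\ell_y\ge n^{1/5}$ at the first such visit, then it spends at most $n^{-2}$ at $y$ between that visit and time $n+2$.

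We deduce that the values $\theta_x(r)$, $x\in S$, eventually differ by at most $r^{9/10}$. Suppose not, and let $r'\le r$ be the last visit to the vertex $x\in S$ with the largest value. Then $r'\ge r^{9/10}-C$. At time $r'$, a gap of size $cr^{9/10}$ in the log-weights splits $S$ into an upper set containing $x$ and a nonempty lower set.

Apply the preceding paragraph inductively on unit intervals up to time $r^4$. The walk visits the upper set in each interval, and its total time in the lower set is at most $1$. Meanwhile the gap persists, because $\tilde T_y'\ge c$ on $S$. So $\theta_y(r^4)\le r+C$ on the lower set, contrary to (3.4).

It follows that $\theta_x(r)=(1+O(\varepsilon))\theta$ on $S$ and $T(r)=(q+O(\varepsilon))\theta$. This proves the estimates of $w_y$ and $s_x$.

A vertex visited infinitely often has a neighbor with infinite local time. By (3.6), that neighbor has $\nu=1$ and is adjacent to $S$. Applying (4.1) to these two edges gives $s_y\preceq e^{-\theta}$. For the other vertices, $s_y$ is eventually zero. The last estimate now follows from (4.1). ∎

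Let $J=A\,\mathrm{diag}(q)$. Its columns off $S$ vanish, and its block on $S$ is a reversible stochastic matrix with zero diagonal. Its eigenvalues $\mu_i$ therefore lie in $[-1,1]$ and sum to zero. One of them is $1$, and exactly $n_+$ are positive. Write $\Delta=\Delta^u+\Delta^c$ for the spectral splitting into positive and nonpositive eigenvalues of $J$.

Put $\delta(\theta)=e^{-(1/2-\varepsilon)\theta}$. Call a curve on $[\theta_0,\infty)$ *admissible* if
$$|\lambda|\le C\theta,\qquad|e^{\lambda-\theta}-q|\le\varepsilon,\qquad|\lambda'-Ae^{\lambda-\theta}|\le\delta .$$
By (4.2), the aligned curve $\lambda$ is admissible on $\Omega$, for a deterministic $\theta_0$.

**Lemma 7.** *The difference $\Delta$ of two admissible curves satisfies $|\Delta^u|\le C\varepsilon|\Delta^c|+C\delta$.*

*Proof.* We have
$$\Delta'=(J+O(\varepsilon))\Delta+O(\delta).\tag{4.4}$$
Let $\mu$ be the least positive eigenvalue of $J$. In suitable norms, and up to errors $C\varepsilon|\Delta|+C\delta$, we have $|\Delta^u|'\ge\mu|\Delta^u|$ and $|\Delta^c|'\le\mu|\Delta^c|/2$. For large $C'$ and small $\varepsilon$, the function $Y=|\Delta^u|-C'\varepsilon|\Delta^c|-C'\delta$ thus satisfies $Y'\ge3\mu Y/4$. Since $|\Delta|=O(\theta)$, it is never positive. ∎

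### 4.2. Case $\beta=1$

Fix $x\in S$. Lemma 6 gives $|\theta_x(r)-\theta_{x'}(r)|\preceq e^{-\theta/2}$ for all $x'\in S$. Use (4.3) at vertices adjacent to $S$. At any other vertex $y$, (4.2) and Lemma 6 show that both $T_y(r)$ and $\tilde T_y(\theta_x(r))$ are within $e^{(\varepsilon'-1/2)\theta}$ of $T_y(\infty)$. Hence
$$|\ell(r)-\lambda(\theta_x(r))|\preceq e^{-\theta/2}.\tag{4.5}$$

Now assume $n_+\ge2$. Let $N(\theta)$ be the least number of sets of diameter $\delta(\theta)$ covering the positions of admissible curves at time $\theta$. Take $L$ large, and then $\varepsilon$ small.

Suppose two admissible curves are within $\delta(\theta)$ at time $\theta$. By variation of constants in (4.4), the component of $\Delta(\theta+L)$ in the generalized eigenspace of $\mu\le0$ is at most
$$L^Ce^{(\mu+1/2)^+L}\,\delta(\theta+L).$$
Lemma 7 shows that the positive eigenspaces cost only a constant factor in the covering. Therefore
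$$N(\theta+L)\le L^C\exp\Big(L\sum_{\mu_i\le0}(\mu_i+\tfrac12)^+\Big)N(\theta).$$

Iterate this bound, letting $L\to\infty$ slowly as $\varepsilon\to0$. For $\theta\in\theta_0+L\mathbb N$, let $\mathcal B$ be the $e^{(\varepsilon'-1/2)\theta}$-neighborhood of all positions of admissible curves during $[\theta,\theta+L]$. It is covered by $N(\theta)$ thin tubes about Lipschitz arcs. So
$$\mathrm{Leb}(\mathcal B)\preceq N(\theta)e^{-(m-1)\theta/2}\preceq e^{-\chi\theta},\qquad\chi=\frac{n_+-1}2+\sum_{\mu_i<0}\min\big(|\mu_i|,\tfrac12\big).$$

The positive eigenvalues sum to more than $1$. Hence the negative ones have total modulus greater than $1$, and there are at least two of them. The last sum therefore exceeds $1/2$, and $\chi>1$.

On $\Omega$, by (4.5), $\ell(r)\in\mathcal B$ for a set of times $r\le C\theta$ of measure at least $1$. On $\mathcal B$ all weights are $\preceq e^\theta$. Lemma 1 gives $\mathbb P(\Omega)\preceq e^{(1-\chi)\theta}$. Letting $\theta\to\infty$ proves Proposition 2 in this case.

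### 4.3. Case $\beta<1$

Put $\beta_+=\max(\beta,0)$. Call an edge $xy$ *strong* if $\nu_x+\nu_y>1+\beta_+$, and let $1+\gamma$ be the least value of $\nu_x+\nu_y$ on a strong edge. Thus $\beta_+<\gamma\le1$.

Let $V_1,\dots,V_k$ be those components of the graph of strong edges that meet $S$. Then $k\ge2$, and all edges within $S$ are strong. Choose $x_i\in V_i\cap S$ and put $u_i^*=U_{x_i}(\infty)$. Let $n$ be large and $\theta=n/\|q\|_1$.

We show that on $\Omega$ the values $u_i^*$ can be predicted at time $n$. The prediction is so accurate that a supermartingale would then grow exponentially.

*Step 1: prediction.* Take two trajectories in $\Omega$ with the same $W$ and the same path up to time $n$. Mark the second with $\circ$. Choose $s=e^{-\theta_*}\approx e^{-\theta}$ so that all remaining times at $n$ are at most $\varepsilon s$ for both. Put $\eta_y=(s_y(n)-s_y^\circ(n))/s$.

Both aligned states at $\theta_*$ are read from the common past, so
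$$\tilde T_y(\theta_*)-\tilde T_y^\circ(\theta_*)=\int_s^{s(1+\eta_y)}\hat w_y(\sigma)\,d\sigma.$$
On this interval, (4.2) gives
$$s\hat w_y=q_y+O(\varepsilon),\qquad s\hat w_y\preceq e^{(\nu_y-1)\theta}+e^{-\theta/2}.$$
If $y$ has a neighbor in $V_i\cap S$, Lemma 6 gives $|\eta_y-\eta_{x_i}|\preceq e^{-\nu_y\theta/2}+e^{-\gamma\theta/2}$. If $\nu_y=0$, the integral is $\preceq e^{-\theta/2}$ in absolute value. Therefore
$$\lambda(\theta_*)-\lambda^\circ(\theta_*)=\sum_i\eta_{x_i}A(q1_{V_i})+O\big(\varepsilon\max_i|\eta_{x_i}|\big)+O\big(e^{(\varepsilon'-\gamma/2)\theta}\big).$$

The vector $A(q1_{V_i})$ equals $1_{V_i}$ on $S$. These vectors are thus linearly independent eigenvectors of $J$ with eigenvalue $1$. Lemma 7 yields $\max_i|\eta_{x_i}|\preceq e^{-\gamma\theta/2}$.

Let $\hat u=\mathbb E[u^*1_\Omega\mid\mathcal F_n]/\mathbb P(\Omega\mid\mathcal F_n)$. We have shown that, almost surely on $\Omega$,
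$$|u^*-\hat u|\preceq e^{-(1+\gamma/2)\theta}.\tag{4.6}$$

*Step 2: a supermartingale.* Fix $\kappa>0$ with $(1+\kappa)(1+\beta_+/2)<1+\gamma/2$. Put $n'=(1+\kappa)n$ and $\theta'=(1+\kappa)\theta$.

For an $\mathcal F_n$-measurable $u\in\mathbb R^k$, let $\Phi_i=\sqrt{u_i-U_{x_i}}$. Let $h=\sum_i\omega_i\Phi_i$ be the $\mathcal L$-harmonic extension of the values $h(x_i)=\Phi_i$, where the $\omega_i$ are hitting probabilities. Write $\partial h=\sum_i\omega_i'\Phi_i$. As in Lemma 3,
$$M_r=\frac{h(X_r)}{\prod_i\Phi_i(r)}\exp\Big(-\int_n^r\frac{\mathcal Lh+\partial h}h(X)\Big),$$
killed when some $\Phi_i$ vanishes, is a nonnegative supermartingale.

By the Dirichlet principle, the energy $\mathcal E=\sum_{xy}w_xw_y(h(x)-h(y))^2$ increases with the weights. Hence $\mathcal E'\ge(\mathcal Lh/h)(X)$, and
$$\int_n^{n'}\frac{\mathcal Lh}h(X)\le\mathcal E_{n'}.$$

*Step 3: choice of $u$.* Let $\eta=e^{-(1+\beta_+/2+\varepsilon')\theta'}$. On $\Omega$, let $u_i$ be $U_{x_i}(n')+s_{x_1}(n')$, rounded up to a multiple of $\eta$. Lemma 6 gives $|s_{x_i}(n')-s_{x_1}(n')|\preceq\eta$. By (4.6), this $u$ is one of at most $e^{\varepsilon'\theta}$ candidates that are $\mathcal F_n$-measurable.

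For this $u$ we have $\Phi_i(r)^2\approx e^{-r/\|q\|_1}$ on $[n,n']$. At time $n'$, we have $|\Phi_i-\Phi_j|\preceq\eta e^{\theta'/2}$. Compare $h$ with the function equal to $\Phi_i$ on $V_i$ and to $\Phi_1$ elsewhere. That function changes only across edges that are not strong. This gives $\mathcal E_{n'}\le1$ for a suitable $\varepsilon'$ in the definition of $\eta$.

We always have $|\partial h/h|\le C$. For $z\in V_i\cap S$ and $j\ne i$, the standard bound on hitting probabilities by effective conductances gives
$$\omega_j(z)\le\frac{C_{\rm eff}(z,V_i^c)}{C_{\rm eff}(z,x_i)}\preceq e^{-(\gamma-\beta_+)\theta}\qquad(z\ne x_i).$$
Since $\partial h(z)=\sum_{j\ne i}\omega_j'(z)(\Phi_j-\Phi_i)$, the ratio $|\partial h/h|$ is exponentially small on $S$. By Lemma 6, its integral along the walk over $[n,n']$ is at most $\varepsilon'\theta$.

Altogether, on $\Omega$ one of the candidates satisfies
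$$M_{n'}/M_n\succeq e^{(k-1)\kappa\theta/2}.$$
Markov's inequality and a union bound give $\mathbb P(\Omega)\preceq e^{-\kappa\theta/2}$. Letting $n\to\infty$ completes the proof of Proposition 2. ∎

### 4.4. Proof of Theorem 2

The equilibria with $\beta<1$ or $n_+\ge2$ are covered by countably many of the neighborhoods in Proposition 2. So $v^*$ almost surely has $\beta=1$ and $n_+=1$. Let $S$ now denote its support.

Suppose that $x,y,z\in S$, that $y\sim z$, and that $x$ is adjacent to neither. Then $f=2e_x-e_y-e_z$ satisfies
$$\langle f,Af\rangle=2,\qquad\langle f,Av^*\rangle=0,\qquad\langle v^*,Av^*\rangle>0.$$
This contradicts $n_+=1$. Hence nonadjacency is an equivalence relation on $S$, and $S$ is complete $d$-partite. The equation $Av^*=1$ on $S$ forces $d\ge2$ and gives each part $v^*$-mass $1/(d-1)$.

Another countable covering allows us to use (4.5). For $x\in S$ it yields $e^{-\theta_x(r)}w(r)\to v^*$. For each $y$, either $Z_y/w_y\to1$ or both are bounded. Therefore
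$$\frac{Z(n,\cdot)}n\to\pi_\infty=\frac{d-1}d\,v^*,\qquad\frac{\log Z(n,y)}{\log n}\to(Av^*)_y\le1.$$
Finally, a vertex visited infinitely often has a neighbor with infinite local time. By (3.6) that neighbor lies in $S^*$, and so it is adjacent to $S$. ∎

**Remark.** Let $\mathcal G$ be complete-like, with at least three interior vertices. If $y$ is a leaf attached to $i$, and $j\ne i$ is interior, then $w_j/w_y$ is nondecreasing. So $y\in S$ would put two adjacent interior vertices other than $i$ in $S$. Neither is adjacent to $y$, which contradicts part 1 of Theorem 2. Thus $S$ contains no leaf. By part 2 it contains every interior vertex, and $\pi_\infty$ is uniform on them. This is Theorem 1 of [5].
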